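# Synchronization by noise and the mass gap for $P(\varphi)_2$ at almost every external field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be any real polynomial of even degree at least four with positive leading coefficient. We prove that the planar field theory with interaction $P(\varphi)-h\varphi$ has a mass gap whenever its pressure has a quadratic upper bound at $h$. This condition holds on an open set of fields of full Lebesgue measure. For the same fields, the lattice stochastic quantization equation in infinite volume synchronizes exponentially fast, uniformly in the initial condition and in the mesh. No smallness, symmetry or mixing assumption is made.

## 1. Introduction

This paper concerns synchronization by noise for the order-preserving equation
$$d\varphi=\big(\Delta\varphi-\varphi\,-:\!P'(\varphi)\!:+\,h\big)dt+\sqrt2\,dW\qquad\text{on }\mathbb R^2,\tag{1.1}$$
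and the decay of correlations in its equilibrium, the $P(\varphi)_2$ measure. Here $W$ is a cylindrical Wiener process, and $P$ has degree $2q\ge4$ and positive leading coefficient.

Flandoli, Gess and Scheutzow [FGS17] showed that order-preserving random dynamical systems synchronize, provided they are strongly mixing and the invariant measure concentrates on intervals. In infinite volume, mixing is the real difficulty. It fails at first order phase transitions, and it is slow at critical points. We show that such values of $h$ are exceptional for every $P$.

Let $p(h)$ be the pressure of the theory. We say that the *susceptibility is finite at $h$* if, for some $B<\infty$,
$$p(h+\lambda)+p(h-\lambda)-2p(h)\le B\lambda^2\qquad(0<\lambda\le1).\tag{F}$$
Since $p$ is convex, (F) holds for almost every $h$.

Our first main result (Theorem 5.1) is that **(F) implies a mass gap**. More precisely, the periodic $P(\varphi)_2$ measures converge to a measure in which all bounded local observables decorrelate at a fixed exponential rate. Moreover, the set of fields satisfying (F) is open.

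The second main result (Theorem 4.1) is that **(F) implies exponential synchronization**. For the discretization of (1.1) on $\varepsilon\mathbb Z^2$ there is a stationary solution $a_t$ such that, for every unit square $S$,
$$\mathbb E\sup_{\xi}\int_S|\varphi_t(\xi)-a_t|\le Ce^{-ct}\qquad(t\ge1).\tag{1.2}$$
The supremum runs over all initial conditions, and $C,c$ do not depend on the small mesh $\varepsilon$. Any continuum limit of the coupled solutions inherits this rate. Convergence of the lattice dynamics is not proved here, and the proof of the mass gap does not need it.

The argument has three parts.

1. After Wick renormalization the drift is not one-sided Lipschitz. We prove a substitute whose random constant has all exponential moments, uniformly in the initial and boundary data. This lets us couple two ordered solutions exactly along a contour, at an entropy cost *linear* in their mean difference.
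2. Together with (F), this shows that a boundary at distance $n$ has influence $O(1/n)$.
3. In the plane, such an influence has bounded total mass on a contour of length $n$. Each of many concentric contours then has a fixed chance of screening it completely. This improves $O(1/n)$ to $o(1/n)$, which in turn implies exponential decay.

We now comment on earlier work. A mass gap is known at weak coupling [GJS74], at large external field [S74], and in low temperature regimes accessible to cluster expansions [I81]. For even quartic $P$ it is known for all $h\neq0$ [GRS75b], by the Lee–Yang theorem, which fails for general $P$. For general $P$, differentiability of the pressure gives uniqueness of the state [FS77], but no rate. To our knowledge, a gap for general $P$ outside perturbative regimes was not known.

Synchronization for the quartic equation on a torus was proved in [GT20]. The infinite volume results [DHYZ25, BDW25, DG26] concern quartic interactions at high temperature, and [DHYZ25] rests on estimates for the linearized equation.

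Several tools are borrowed:

- the decomposition of [DD03] and Nelson's cutoff argument [N66];
- bounds independent of the data, as in [TW18, MW20];
- time-dependent exponents [DS84] and weights [HL15];
- coupling by change of measure [ATW06];
- finite-size criteria and the doubling argument for attractive systems [H85, MO94].

The balance between a perimeter and the square root of an area recalls the argument of [AW90].

Section 2 contains the pathwise estimates and the coupling. Section 3 treats the influence of the boundary, Section 4 synchronization, and Section 5 the continuum limit.

### 1.1. Notation

Let $\varepsilon=2^{-k}$ and $\mathbb L=\varepsilon\mathbb Z^2$. We write $\int_Af=\varepsilon^2\sum_{x\in A}f(x)$, and $\nabla,\Delta$ for the discrete gradient and Laplacian. Norms without an index are $L^2$ norms. A norm of $\nabla f$ on $A$ uses only edges inside $A$.

A *dyadic square* of side $d\in[\varepsilon,1]$, with $d$ a power of two, is a set $\mathbb L\cap(dj+[0,d)^2)$, $j\in\mathbb Z^2$. A *cell* is a dyadic square of side one. Its corner is $x_S$, and $S_0$ is the cell with corner $0$. We write $3S,5S$ for concentric dilates. Set $\Lambda_n=\mathbb L\cap[-n,n)^2$, with outer vertex boundary $\partial\Lambda_n$, and $\langle x\rangle=(1+|x|^2)^{1/2}$.

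Relative entropy is denoted by $H$ and total variation distance by $\mathrm{TV}$. Unless stated otherwise, constants depend only on $P$ and on a bound for $|h|$. They never depend on $\varepsilon$.

## 2. Order-preserving lattice dynamics

Put $P_c=e^{-c\partial^2/2}P$. Let $c_\varepsilon$ be the one-site variance of the Gaussian field on $\mathbb L$ with covariance $(1-\Delta)^{-1}$. Spins take values in $[-1/\varepsilon,1/\varepsilon]$. This truncation provides maximal and minimal configurations and disappears as $\varepsilon\to0$.

The Gibbs measure in a box $D=\Lambda_n$ with given values on $\partial D$ has density proportional to
$$\exp\Big(-\tfrac12\|\nabla\varphi\|^2-\int_D\big(\tfrac12\varphi^2+P_{c_\varepsilon}(\varphi)-h\varphi\big)\Big),$$
where the edges to $\partial D$ are included. A measure is *Gibbs in $D$* if these are its conditional laws given the outside.

For $D$ a box with frozen boundary values, or $D=\mathbb L$, consider
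$$d\varphi=\big(\Delta\varphi-\varphi-P'_{c_\varepsilon}(\varphi)+h\big)dt+\sqrt2\,dW\quad\text{in }D,\tag{2.1}$$
with reflection at $\pm1/\varepsilon$. The $\varepsilon W(x)$ are independent standard Brownian motions.

We use the following standard facts. Equation (2.1) is pathwise well posed, and it is order-preserving in the initial and boundary values. In a box it is ergodic, and the Gibbs measure is invariant. Gibbs measures in boxes and on tori satisfy the FKG inequality, and in boxes they increase with the boundary values.

An *ordered pair* $(\varphi,\varphi')$ consists of a solution $\varphi'$ of (2.1) and a solution $\varphi$ of (2.1) with the extra drift $-k(\varphi-\varphi')$. Both use the same noise, and the initial and boundary values of $\varphi$ dominate those of $\varphi'$. The function $k(x,t)\ge0$ is deterministic and locally bounded for $t<1$. The pair is *free* if $k=0$.

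By comparison, $w=\varphi-\varphi'\geq0$. Reflection can only decrease $w$ where it is positive, and $dw$ does not charge $\{w=0\}$. Hence
$$dw\le(\Delta w-Qw-kw)\,dt,\qquad Q=\int_0^1P''_{c_\varepsilon}(\varphi'+\sigma w)\,d\sigma.\tag{2.2}$$

On the time interval $[0,1]$ let $Z$ solve $dZ=(\Delta-1)Z\,dt+\sqrt2\,dW$ on $\mathbb L$. We start it from an independent sample of its invariant law, and put $v=\varphi'-Z$.

Appendix A defines, for each cell, a process $N_S(t)\ge2$ controlling the Wick powers $Z^{:j:}$, and a variable $\mathcal N_S\ge2$. These depend only on $Z$, so they are **independent of the data at time $0$**. They satisfy $\|\mathcal N_S\|_{L^p}\le Cp^C$ for all $p\ge1$.

We write $\Xi$ for any variable $C\exp(C\log^{q-1}\mathcal N)$, where $\mathcal N\geq2$ is a function of $Z$ obeying such moment bounds. All moments of $\Xi$ are bounded uniformly in $\varepsilon$.

**Lemma 2.1.** *Let $S'$ be a dyadic square of side $d$ in a cell $S\subset D$, and assume $3S'\subset D$ or $d=\varepsilon$. Every ordered pair satisfies, for $0<s<1$,*
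$$\sup_{s\le t<1}\int_{S'}(v^2+w^2)+\int_s^1\big(\|\nabla v\|_{S'}^2+\|\nabla w\|^2_{S'}\big)dt\le\Big(\frac{\mathcal N_S}{sd}\Big)^C.$$

*Proof.* Let $M=\sup_{3S\times[0,1]}|Z|$ and $\sigma=\min(s,d)$. The left side is at most $C(\varepsilon^{-1}+M)^C$. This suffices if $M>1/\varepsilon$, since then $M\le\mathcal N_S$. It also suffices if $\sigma\le16\sqrt\varepsilon$. We exclude both cases. Then reflection can only decrease $v^2$.

For $0\le r\le\sigma/2$ let $U_r$ be the $r$-neighbourhood of $S'$ in the maximum norm. Put
$$e_r=\int_{U_r}\big(|\nabla v|^2+|\nabla w|^2+v^{2q}+w^{2q}\big),\qquad E_r=1+\sup_{s-r\le t<1}\int_{U_r}(v^2+w^2)+\int_{s-r}^1e_r\,dt.$$
Let $r'=r+\gamma$ with $\gamma\ge4\varepsilon$. Take a space-time cutoff $\chi$ between the two cylinders, with first derivatives $O(1/\gamma)$. Test the equation for $v$ with $\chi^2v$, and the equation for $w$ with $\chi^2w$. Drop the favourable term containing $k$, and expand
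$$P'_{c_\varepsilon}(Z+u)=\sum_jP^{(j+1)}(u)Z^{:j:}/j!.$$

The terms with $j=0$ are coercive:
$$v(P'(v)-h)\ge cv^{2q}-C,\qquad w\big(P'(v+w)-P'(v)\big)\ge cw^{2q}-Cw^2.$$
Each other term is $\int fZ^{:j:}$, where $f=\chi^2R(v,w)$ and $R$ is a polynomial of degree at most $2q-1$. Hölder's and Sobolev's inequalities give
$$\|f\|_{L^1}\le C(1+e_{r'})^{1-1/(2q)},\qquad\|\nabla f\|_{L^1}\le C\gamma^{-C}(1+e_{r'})^q.$$
By (A.1), with $\kappa=1/(4q^2)$ and $\delta=1/(4q)$, such a term is at most
$$C\gamma^{-C}(1+e_{r'})^{1-\delta}\sum_{\tilde S\subset3S}N_{\tilde S}(t).$$
The terms with derivatives of $\chi$ are at most $C\gamma^{-2}(1+e_{r'})^{1/q}$. Hölder's inequality in time now yields
$$E_r\le C\gamma^{-C}\mathcal N_S\,E_{r'}^{1-\delta}.$$

Iterate this with $\gamma_i=\sigma2^{-i-2}$ as long as $\gamma_i\ge4\varepsilon$. The number $J$ of steps satisfies $2^J\ge c/\sqrt\varepsilon$. At the last step use the trivial bound $E\le C\varepsilon^{-C}$. Then
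$$\log E_0\le C\log(\mathcal N_S/\sigma)+C(1-\delta)^J\log(2/\varepsilon),$$
and the last term is bounded. ∎

In particular, every solution in a domain $D\supset\Lambda_2$ satisfies
$$\mathbb E\Big|\int_{S_0}\varphi_t\Big|^2\le C\qquad(t\ge1).\tag{2.3}$$
The same bound therefore holds under every measure that is Gibbs in $\Lambda_2$.

The next estimate replaces the one-sided Lipschitz condition. The dependence on the solutions is only logarithmic, and this is what makes it usable.

**Proposition 2.2.** *For every ordered pair and every cell $S\subset D$ there is $K_S(t)\ge2$ with $\int_s^1K_S\,dt\le(\mathcal N_S/s)^C$ for $0<s<1$, such that for all $g$ and $0<\alpha\le1$,*
$$\int_S\big(cw^{2q-2}-Q\big)g^2\le\alpha\|\nabla g\|_S^2+C\log^{q-1}\!\big(K_S(t)/\alpha\big)\|g\|_S^2.\tag{2.4}$$

*Proof.* *Step 1.* Fix a dyadic square $S'\subset S$ of side $d$, and put $u=v+\sigma w$ with $\sigma\in[0,1]$. Let $Z_r$ be the average of $Z$ over dyadic squares of side $r$. Its variance is $c_r\le C\log(2/r)$. We have
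$$P''_{c_\varepsilon}(Z+u)=P''_{c_r}(Z_r+u)+\sum_j\tfrac1{j!}P^{(j+2)}(u)\big(Z^{:j:}-Z_r^{:j:}\big).$$
By Young's inequality, $P''_{c_r}(y)\ge cy^{2q-2}-C(1+c_r)^{q-1}$. So the average over $\sigma$ of the first term is at least $cw^{2q-2}-C\log^{q-1}(2/r)$.

Let $K'=N_S(t)+\|v\|^2_{H^1(S')}+\|w\|^2_{H^1(S')}$. By (A.1) and Sobolev's inequality, the integral of the sum against $g^2$ over $S'$ is at most
$$r^{\kappa/4}(K'/d)^C\|g\|^2_{H^1(S')}$$
in absolute value. Choose the largest dyadic $r$ for which the prefactor is at most $\alpha$. If this $r$ is below $\varepsilon$, take $r=\varepsilon$, for which the sum vanishes. This proves (2.4) on $S'$, with $K'/d$ in place of $K_S$.

*Step 2.* Partition $S$ into the maximal dyadic squares $S'$ with $3S'\subset D$ and the remaining single sites. Let $d(x)$ be the side of the piece containing $x$. For a large constant $A$ put
$$K_S=N_S+\sum_{S'}d(S')^A\big(\|v\|^2_{H^1(S')}+\|w\|^2_{H^1(S')}\big).$$
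Lemma 2.1 gives the required bound on $\int_s^1K_S$. Summing Step 1 over the pieces gives (2.4) with the extra term $C\int_S\log^{q-1}(2/d(x))\,g^2$.

The set $\{x\in S:d(x)\le b\}$ has measure at most $Cb$. By the embedding $H^1\subset L^4$, the extra term is therefore at most
$$C\log^{q-1}(2/b)\|g\|_S^2+Cb^{1/4}\|g\|_{H^1(S)}^2.$$
Take $b=c\alpha^4$, and replace $\alpha$ by $\alpha/2$. ∎

**Lemma 2.3.** *Consider a free pair and a cell $S$. Let $\ell\ge10$ and $x_S+\Lambda_{\ell+2}\subset D$. Put*
$$z_S=\int_{x_S+\Lambda_\ell}e^{-|x-x_S|}w_0,\qquad b_S=e^{-\ell}\int_0^1\!\!\int_{x_S+\Lambda_\ell}(1+w^2),\qquad\beta_S=b_S+\sqrt{b_S}.$$
*Then*
$$\sup_{1/2\le t\le1}\|w_t\|_{5S}\le\Xi\,(z_S+\beta_S).$$
*If $D=\mathbb L$, this also holds with $\ell=\infty$ and $\beta_S=0$.*

*Proof.* Assume $x_S=0$. Let $\chi$ be a smooth cutoff that equals one on $\Lambda_{\ell-2}$ and is supported in $\Lambda_{\ell-1}$. Set
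$$p=\min(1+2t,2),\quad\omega=\chi^2e^{-p(1+t)\langle x\rangle},\quad g=\sqrt{\omega w^p},\quad U=\|g\|^2.$$
For $a,b\ge0$, the weighted arithmetic–geometric mean inequality gives
$$b^p-a^p-pa^{p-1}(b-a)\ge(p-1)(b^{p/2}-a^{p/2})^2.$$
Apply this to (2.2) and sum by parts. We use $p-1\ge t$ and
$$|\Delta\omega|+|\nabla\sqrt\omega|^2\le C\omega+Ce^{-\ell}1_{\Lambda_\ell}.$$
The derivative of the exponent produces
$$\dot p\,\omega w^p\log w=\tfrac{\dot p}p\,g^2\big(\log g^2+p(1+t)\langle x\rangle-\log\chi^2\big).$$
Its middle term cancels against part of $\partial_t\omega$. We obtain, in the sense of measures,
$$\dot U\le-\tfrac t2\|\nabla g\|^2-p\int Qg^2+\tfrac{\dot p}p\int g^2\log g^2+\int(C-\langle x\rangle)g^2+Ce^{-\ell}\int_{\Lambda_\ell}(1+w^2).$$

Jensen's inequality and $\|g\|_{L^4}^4\le C\|g\|^2\|\nabla g\|^2$ give
$$\int g^2\log g^2\le U\log U+\tfrac t8\|\nabla g\|^2+U\log(C/t).$$
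Use (2.4) with $\alpha=t/8$ in each cell, and put $K_*=\sum_{\tilde S}\langle x_{\tilde S}\rangle^{-3}K_{\tilde S}$. For $x\in\tilde S$,
$$C\log^{q-1}(K_{\tilde S}/\alpha)\le C'\log^{q-1}(K_*/t)+\langle x\rangle.$$
Hence, with $L(t)=C\log^{q-1}(K_*/t)$,
$$\dot U\le\tfrac{\dot p}pU\log U+LU+Ce^{-\ell}\int_{\Lambda_\ell}(1+w^2).$$

Let $Y=(U+\beta_S^p)^{1/p}$. Since $\beta_S^p\ge b_S$, the last inequality gives
$$\log Y(t)\le\log Y(0)+\int_0^1L\,dt+C.$$
Finally, $\int_s^1K_*\,dt\le\mathcal Ns^{-C}$, where $\mathcal N=\sum\langle x_{\tilde S}\rangle^{-3}\mathcal N_{\tilde S}^C$. Jensen's inequality on each interval $[2^{-i-1},2^{-i}]$ gives
$$\int_0^1L\,dt\le C\log^{q-1}\mathcal N.\tag{2.5}$$
This proves the claim, because $Y(0)\le z_S+\beta_S$ and $p=2$ for $t\ge1/2$. For $\ell=\infty$, take $\chi=1$. ∎

**Lemma 2.4.** *Consider a free pair with deterministic data and a finite set $\Gamma\subset D$. Let $\mathcal S$ be the set of cells in $D$ within distance one of $\Gamma$. Assume that $5S\subset D$ for all $S\in\mathcal S$, or that the two boundary conditions coincide. Then the relative entropy between the laws of $\varphi_1|_\Gamma$ and $\varphi_1'|_\Gamma$, in either order, is at most*
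$$\sum_{S\in\mathcal S}\mathbb E\Big[\Xi\sup_{1/2\le t\le1}\|w_t\|^2_{5S}\Big].$$

*Proof.* Put $\tau(x,t)=\operatorname{dist}(x,\Gamma)^2+1-t$. For a large constant $A$, let $k=A/\tau$ if $t\ge1/2$ and $\operatorname{dist}(x,\Gamma)\le1$, and $k=0$ otherwise. Let $(\tilde\varphi,\varphi')$ be the ordered pair with this $k$ and the same data. By comparison, $0\le\tilde w\le w$.

Fix $S\in\mathcal S$. Let $\chi$ be the square of a Lipschitz cutoff that equals one on $S$ and is supported in $3S$. Put
$$g=\chi\tilde w/\sqrt\tau,\qquad G=\chi\tilde w/\tau.$$
Testing (2.2) with $\chi^2\tilde w/\tau$ gives, for $t\ge1/2$,
$$\tfrac12\tfrac d{dt}\|g\|^2\le-\|\nabla g\|^2-\int\tilde Qg^2+I-(A-\tfrac12)\|G\|^2+A\|\tilde w\|^2_{5S}.$$
Here $I$ is the integral over edges $xy$ of $\tilde w_x\tilde w_y|\nabla(\chi/\sqrt\tau)|^2$.

Suppose $\chi_x\ge\chi_y$. Since $\sqrt\tau$ is $1$-Lipschitz in space,
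$$|\nabla(\chi/\sqrt\tau)|^2\le\frac{2\chi_x\chi_y}{\tau_x\tau_y}+\frac{C\chi_x}{\tau_x}.$$
Thus $I\le C\|G\|^2+C\|\tilde w\|^2_{5S}$.

Apply (2.4) with $\alpha=1$, and let $L(t)$ be the largest resulting coefficient among the cells of $3S\cap D$. Then $Lg^2\le G^2+L^2\tilde w^2$, and $\int_{1/2}^1L^2dt\le\Xi$. For $A$ large we conclude that
$$\sup_{1/2\le t<1}\|g_t\|^2+\int_{1/2}^1\|G_t\|^2dt\le\Xi\sup_{1/2\le t\le1}\|w_t\|^2_{5S}.$$

The first term forces $\tilde\varphi_1=\varphi_1'$ on $\Gamma$. The second controls $\int_0^1\!\int_Sk^2\tilde w^2$. Now $\tilde\varphi$ solves (2.1) with the data of $\varphi$ and the noise $W-2^{-1/2}\int k\tilde w\,dt$. By Girsanov's theorem (see [L13]), the law of this noise has entropy at most $\frac14\mathbb E\int_0^1\!\int k^2\tilde w^2$ relative to the law of $W$.

This proves the bound in one order. The other order follows from the substitution $\varphi\mapsto-\varphi$. ∎

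**Proposition 2.5.**

*(i) Let $r\ge1$ and $\ell\ge10$ be integers, and let $D=\Lambda_{r+2\ell}$. Let $\pi\ge\pi'$ be stochastically ordered laws on $D\cup\partial D$, both Gibbs in $D$. Assume $\theta\ge e^{-\ell/3}$ and*
$$\pi(\varphi(x))-\pi'(\varphi(x))\le\theta\,e^{\operatorname{dist}(x,\partial\Lambda_r)/2}\qquad(x\in\Lambda_{r+\ell+3}).$$
*Then their restrictions to $\Lambda_r\cup\partial\Lambda_r$ satisfy*
$$H(\pi|\pi')+H(\pi'|\pi)+\mathrm{TV}(\pi,\pi')\le C_*r\theta.$$

*(ii) Let $D=\mathbb L$, let $F$ be continuous in the product topology, and let $\xi\ge\xi'$. Then*
$$|\mathbb EF(\varphi_1(\xi))-\mathbb EF(\varphi_1(\xi'))|\le C\operatorname{osc}(F)\int(\xi-\xi').$$

*(iii) Let $D=\Lambda_n$ with $n\ge2$, and let $\pi$ be the Gibbs measure for some boundary values. There is $a_n>0$, independent of $\varepsilon$ and of all data, such that*
$$\Big|\mathbb E\int_{S_0}\varphi_j-\pi\Big(\int_{S_0}\varphi\Big)\Big|\le C(1-a_n)^{j-1}\qquad(j=1,2,\dots).$$

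*Proof.* (i) Take an ordered coupling of $\pi$ and $\pi'$ at time $-1$. Run (2.1) in $D$ with the same noise for both. This preserves the marginals and the order.

Condition on the past $\mathcal F_0$ at time $0$, and apply Lemmas 2.1, 2.3 and 2.4 with $\Gamma=\partial\Lambda_r$. The conditional laws on $\Gamma$ at time $1$ have relative entropy at most
$$C\sum_{S\in\mathcal S}\min(1,y_S^2)\le C\min(y,y^2),$$
where
$$y_S=z_S+\mathbb E[\Xi\beta_S^2\mid\mathcal F_0]^{1/2},\qquad y=\sum_{S\in\mathcal S}y_S.$$
Here we used that $\Xi$ is independent of $\mathcal F_0$.

By assumption, $\mathbb Ez_S\le C\theta$. Lemma 2.1 on the time intervals $[-\frac12,\frac12]$ and $[0,1]$ gives $\|b_S\|_{L^p}\le C_p\ell^2e^{-\ell}$. Hence $\mathbb Ey_S\le C\theta$ and $\mathbb Ey\le Cr\theta$.

Convexity of $H$ gives the entropy bounds on $\Gamma$. Pinsker's inequality, applied before averaging, gives $\mathrm{TV}\le C\,\mathbb Ey$. Both measures have the same conditional law in $\Lambda_r$ given $\Gamma$, so the bounds extend to $\Lambda_r\cup\Gamma$.

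(ii) Argue in the same way with $\ell=\infty$, using $\sum_Sz_S\le C\int(\xi-\xi')$. The resulting total variation bound holds for every finite $\Gamma$. It remains to note that $F$ is a uniform limit of local functions.

(iii) Take the solutions started from $\pm1/\varepsilon$, with equal boundary values. By (2.2) and (2.4),
$$\tfrac d{dt}\|w\|^2\le-c(n)\|w\|^{2q}+L(t)\|w\|^2,$$
where $L$ satisfies (2.5) with constants depending on $n$. So $\sup_{1/2\le t\le1}\|w_t\|^2\le\Xi$, again with constants depending on $n$.

Lemma 2.4 with $\Gamma=D$ bounds the relative entropy at time one. The Bretagnolle–Huber inequality
$$\mathrm{TV}\le1-\tfrac12e^{-H}\tag{2.6}$$
then gives $\mathrm{TV}\le1-a_n$. Each unit of time therefore contracts the oscillation of increasing functions by the factor $1-a_n$. Apply this to $\xi\mapsto\mathbb E\int_{S_0}\varphi_1(\xi)$, which is bounded by (2.3). ∎

## 3. The influence of the boundary

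Let $\mu_n^\pm$ be the Gibbs measures in $\Lambda_n$ with boundary values $\pm1/\varepsilon$, and define
$$\theta_n=\mu_n^+(\varphi(0))-\mu_n^-(\varphi(0)).$$
By monotonicity, $\theta_n$ is nonincreasing. Any two measures that are Gibbs in $x+\Lambda_n$ have means at $x$ differing by at most $\theta_n$. Conversely, if $\Lambda_m\subset x+\Lambda_N$, then
$$\theta_N\le(\mu_m^+-\mu_m^-)(\varphi(x)).\tag{3.1}$$
Averaging (3.1) over $S_0$ and using (2.3) gives $\theta_n\le C$ for $n\ge4$.

Conditioning on $\partial\Lambda_m$ shows that, for $N>m$,
$$\theta_N\le\theta_m\,\mathrm{TV}\big(\mu_N^+|_{\partial\Lambda_m},\mu_N^-|_{\partial\Lambda_m}\big).\tag{3.2}$$

**Lemma 3.1.** *If $m\ge5$ and $C_*m\theta_m\le e^{-2}$, then $\theta_n\le Ce^{-n/(m+1)}$ for all $n\ge4$.*

*Proof.* Put $c=1/(m+1)$. Choose $C_1\ge1$ such that $\theta_n\le C_1e^{-cn}$ for $4\le n<m+20$. We proceed by induction.

Let $\ell\ge10$, and assume the bound for $4\le n\le2\ell$. Consider $\mu^\pm_{m+2\ell}$ at a point $x\in\Lambda_{m+j}$, where $j\in[0,\ell+3]$ is the smallest such integer. The difference of the means is at most
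$$\theta_{2\ell-j}\le eC_1e^{-2c\ell}\,e^{\operatorname{dist}(x,\partial\Lambda_m)/2}.$$
Proposition 2.5(i) and (3.2) give
$$\theta_{m+2\ell}\le C_*m\theta_m\,eC_1e^{-2c\ell}\le C_1e^{-c(m+2\ell+1)}.$$
By monotonicity this covers both $n=m+2\ell$ and $n=m+2\ell+1$. ∎

The next lemma is where the dimension two is decisive.

**Lemma 3.2.** *For all $M,\gamma>0$ there is $n_0$, independent of $\varepsilon$, such that $n\ge n_0$ and $n\theta_n\le M$ imply $\theta_{4n}\le\gamma\theta_n$.*

*Proof.* Let $f(r)$ be the total variation distance between $\mu_{4n}^+$ and $\mu^-_{4n}$ on $\Lambda_r\cup\partial\Lambda_r$. It is nondecreasing in $r$. By (3.2) it suffices to show $f(n)\le\gamma$, so suppose that $f(n)>\gamma$.

Put $\ell=\lceil\sqrt n\rceil$, and let $n\le r\le2n-2\ell$ and $D=\Lambda_{r+2\ell}$. Normalize the positive and negative parts of $(\mu_{4n}^+-\mu_{4n}^-)|_{\partial D}$ to probability measures. Extend them into $D$ by the Gibbs kernel, and call the results $\nu^\pm$. Then
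$$\mu_{4n}^+-\mu_{4n}^-=f(r+2\ell)\,(\nu^+-\nu^-)\quad\text{on }D\cup\partial D.$$

This identity shows that $\nu^+\ge\nu^-$. It also shows that their means differ by at most $\theta_n/\gamma$ in $D$.

For large $n$, Proposition 2.5(i) applies with $\theta=(M/\gamma+1)/n$. It bounds their relative entropy on $\Lambda_r\cup\partial\Lambda_r$ by $A=2C_*(M/\gamma+1)$. By (2.6),
$$f(r)\le(1-\tfrac12e^{-A})f(r+2\ell).$$
We can iterate this $\lfloor n/2\ell\rfloor$ times. For large $n$ that contradicts $f(n)>\gamma$. ∎

Let $\mu^\varepsilon_T$ be the Gibbs measure on the torus of integer side $T$, and let $p_T^\varepsilon$ be $T^{-2}$ times the logarithm of its partition function.

We use two classical facts [GRS75a, GRS76].

- As $\varepsilon\to0$, the laws of smeared fields under $\mu^\varepsilon_T$ converge to the periodic $P(\varphi)_2$ measure $\mu_T$, Wick ordered with respect to the free covariance on $\mathbb R^2$. The partition functions, normalized by the Gaussian one, converge as well.
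- The resulting pressures $p_T$ converge to $p$ as $T\to\infty$.

Our truncation does not affect the first fact. Indeed, the event $\{\max|\varphi|>1/\varepsilon\}$ has Gaussian probability tending to zero, while Nelson's estimate bounds the interaction densities in every $L^r$, $r<\infty$.

**Lemma 3.3.** *Put $\bar\theta_n=\limsup_{\varepsilon\to0}\theta_n$. If (F) holds, then $\liminf_{n\to\infty}n\bar\theta_n<\infty$.*

*Proof.* Let $n$ be large, let $T\ge10n$ be a multiple of $2n$, and put $\mu=\mu_T^\varepsilon$. Tile the torus by translates of $\Lambda_n$. The FKG inequality gives, for every real $\lambda$,
$$\log\mu\big(e^{\lambda\int_{\Lambda_n}\varphi}\big)\le4n^2\big(p_T^\varepsilon(h+\lambda)-p_T^\varepsilon(h)\big).\tag{3.3}$$

On $\Lambda_{3n}$ we have $\mu_{3n}^-\le\mu\le\mu_{3n}^+$, and on $\Lambda_{2n}$ the means differ by at most $\theta_n$. Apply Proposition 2.5(i) with $r=n$, $\ell=\lceil\sqrt n\rceil$ and $\theta=\theta_n+1/n$. On $\Lambda_n$ it gives
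$$H(\mu_{3n}^\pm|\mu)\le C_*(n\theta_n+1).$$

Use the inequality $\pi(X)\le H(\pi|\mu)+\log\mu(e^X)$ with $\pi=\mu_{3n}^\pm$ and $X=\pm\lambda\int_{\Lambda_n}\varphi$, where $0<\lambda\le1$. Add the two inequalities. By (3.1) and (3.3),
$$\lambda\theta_{5n}\le Cn^{-2}(n\theta_n+1)+p_T^\varepsilon(h+\lambda)+p_T^\varepsilon(h-\lambda)-2p_T^\varepsilon(h).$$
Let $\varepsilon\to0$ and then $T\to\infty$. Take $\lambda=\sqrt{n\bar\theta_n+1}/n$, which is at most one for large $n$. Then (F) gives
$$5n\bar\theta_{5n}\le5(C+B)\sqrt{n\bar\theta_n+1}.$$
Hence $n\bar\theta_n$ is bounded along a geometric sequence of ratio five. ∎

**Theorem 3.4.** *If (F) holds at $h$, there are $C,c,\varepsilon_0>0$, depending on $P$ and $h$, such that*
$$\theta_n\le Ce^{-cn}\qquad(n\ge4,\ \varepsilon\le\varepsilon_0).\tag{3.4}$$

*Proof.* By Lemma 3.3 there is $M$ such that $n\bar\theta_n<M$ for infinitely many $n$. Choose $\gamma$ with $4C_*\gamma M\le e^{-2}$. Then choose such an $n$ beyond the threshold of Lemma 3.2. For all small $\varepsilon$, the hypothesis of Lemma 3.1 holds with $m=4n$. ∎

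## 4. Synchronization by noise

Now let $D=\mathbb L$, and let $\varphi^\pm$ start from $\pm1/\varepsilon$. Every solution lies between these two. Put
$$\rho(t)=\mathbb E\big(\varphi_t^+(0)-\varphi_t^-(0)\big).$$
This function is nonincreasing, and $\rho(1)\le C$ by (2.3) and translation invariance.

Start the solution from $1/\varepsilon$ at time $-s$ and let $s\to\infty$. The solutions decrease to a stationary solution $a_t$, which is measurable with respect to the past of the noise.

**Theorem 4.1.** *If (F) holds at $h$, there are $C,c,\varepsilon_0>0$ such that $\rho(t)\le Ce^{-ct}$ for $t\ge1$ and $\varepsilon\le\varepsilon_0$. In particular, (1.2) holds, and the pullback attractor in the product topology is the single point $a_0$.*

*Proof.* Let $\psi^\pm_t(\xi)$ solve (2.1) in $\Lambda_n$ with boundary values $\pm1/\varepsilon$. Any solution on $\mathbb L$ whose initial value equals $\xi$ on $\Lambda_n$ stays between $\psi^-(\xi)$ and $\psi^+(\xi)$. In particular, the law of $a_t$ on $\Lambda_n$ lies between $\mu_n^-$ and $\mu_n^+$.

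*Step 1: qualitative decay.* Translation invariance and Proposition 2.5(iii) give
$$\rho(j)\le\theta_{n-2}+C(1-a_n)^{j-1}.$$
By Theorem 3.4, $\rho(t)\to0$ uniformly in $\varepsilon\le\varepsilon_0$.

*Step 2: doubling.* Let $F_t(\xi)=\mathbb E\varphi_t(\xi)(0)$. This function is continuous, with oscillation $\rho(t)$. Let $X$ equal $a_t$ on $\Lambda_n$ and $\varphi_t^+$ elsewhere. Proposition 2.5(ii) gives
$$\mathbb E\big[F_{t+1}(\varphi_t^+)-F_{t+1}(X)\big]\le C\rho(t)\,\mathbb E\int_{\Lambda_n}(\varphi_t^+-a_t)\le Cn^2\rho(t)^2.$$

The configurations $X$ and $a_t$ agree on $\Lambda_n$. Run $\psi^\pm$ from $a_t$ with the noise after time $t$. Monotonicity and the invariance of $\mu_n^\pm$ give
$$\mathbb E\big[F_{t+1}(X)-F_{t+1}(a_t)\big]\le\mathbb E\big[\psi^+_{t+1}(a_t)(0)-\psi^-_{t+1}(a_t)(0)\big]\le\theta_n.$$
The same argument applies to $\varphi^-$. Therefore
$$\rho(2t+1)\le Cn^2\rho(t)^2+2\theta_n.$$

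*Step 3: iteration.* Suppose $\rho(t)\le e^{-u}$ with $u$ large. Take $n$ to be a suitable multiple of $u$, rounded up. By (3.4),
$$\rho(2t+1)\le e^{-(2u-2\log u-C)}.$$
Step 1 supplies a time $t_0$, independent of $\varepsilon$, with $u_0$ as large as we wish. The recursion $u_{i+1}=2u_i-2\log u_i-C$ then satisfies $u_i\ge c2^i$. The corresponding times satisfy $t_i\le2^i(t_0+1)$. Monotonicity of $\rho$ gives the exponential bound.

Estimate (1.2) follows from order preservation. The pullback limits from $\pm1/\varepsilon$ are ordered and have equal means, so they coincide almost surely. ∎

The last step is the principle behind [FGS17, Proposition 2.4]: ordered random variables with the same law are equal.

## 5. The continuum limit

**Theorem 5.1.** *Let $P$ be a real polynomial of even degree at least four with positive leading coefficient.*

*(i) Condition (F) is equivalent to (3.4). The set $\mathcal R$ of fields at which it holds is open, and its complement has Lebesgue measure zero.*

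*(ii) For $h\in\mathcal R$, the measures $\mu_T$ converge as $T\to\infty$ to a measure $\mu$, in total variation on every bounded region. There are $C,c>0$ such that, for all integers $r,n\ge1$,*
$$|\operatorname{Cov}_\mu(F,G)|\le Cre^{-cn}\|F\|_\infty\|G\|_\infty\tag{5.1}$$
*whenever $F$ depends on the field in $(-r,r)^2$ and $G$ on the field outside $[-r-n,r+n]^2$.*

*(iii) For $h\in\mathcal R$, the Hamiltonian of $\mu$ has a unique ground state and spectrum in $\{0\}\cup[c,\infty)$.*

*Proof.* (i) Theorem 3.4 gives one implication. Conversely, assume (3.4) at $h$.

For fixed $m$, the quantities $\mu_m^\pm(\int_{S_0}\varphi)$ are continuous in $h$, uniformly in $\varepsilon$. To see this, use Proposition 2.5(iii) to approximate them by the corresponding means at a fixed time $j$. Changing $h$ to $h'$ amounts to a shift of the noise, whose total variation cost is at most $Cm\sqrt j\,|h-h'|$. The moment bound (2.3) then gives the continuity.

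Together with (3.1), this yields
$$\theta_{m+2}(h')\le\theta_{m-2}(h)+o(1)\qquad(h'\to h),$$
uniformly in $\varepsilon$. Choose $m$ large. Lemma 3.1 then gives (3.4), with common constants, for all $h'$ near $h$.

Conditioning outside a box around $S_0$ and using (2.3) gives, on large tori,
$$\Big|\operatorname{Cov}_{\mu_T^\varepsilon}\Big(\int_{S_0}\varphi,\int_S\varphi\Big)\Big|\le Ce^{-c\operatorname{dist}(S_0,S)}.$$
Thus $(p_T^\varepsilon)''\le C$ near $h$. Passing to the limit proves (F) in a neighbourhood of $h$.

Finally, (F) holds at every point where the monotone right derivative of $p$ is differentiable, and hence almost everywhere.

(ii) Let $\pi$ be any lattice measure that is Gibbs in $\Lambda_{r+n}$, with $n$ large. Apply Proposition 2.5(i) to $\mu^+_{r+n}\ge\pi$, with $\ell=\lfloor n/4\rfloor$ and $\theta=\theta_{\lfloor n/2\rfloor}+e^{-\ell/3}$. By (3.4), the two measures are within total variation distance $Cre^{-cn}$ on $\Lambda_r$.

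Apply this to the conditional laws of $\mu_T^\varepsilon$ given the outside of $\Lambda_{r+n}$. It gives (5.1) on the lattice torus. It also shows that $\mu_T^\varepsilon$ and $\mu_{T'}^\varepsilon$ are within distance $2Cre^{-cn}$ on $\Lambda_r$ whenever $T,T'>2(r+n+1)$.

Both bounds pass to the limit $\varepsilon\to0$ for bounded continuous functions of finitely many smeared fields. They extend to bounded measurable functions by approximation. So the measures $\mu_T$ form a Cauchy family on each bounded region, and their limit satisfies (5.1).

(iii) The limit $\mu$ inherits translation invariance and reflection positivity from the periodic measures. Bounded local functions of the field in a half-plane give a dense set of vectors in the Osterwalder–Schrader space. Let $\mathbf H$ be the Hamiltonian and $\Omega$ the vacuum. For each such vector, (5.1) gives
$$\langle F,e^{-t\mathbf H}F\rangle-|\langle F,\Omega\rangle|^2\le C_Fe^{-ct}.$$
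The spectral theorem completes the proof. ∎

**Remark 5.2.** The exceptional set cannot be omitted, since $P(\varphi)_2$ models have first order transitions [I81]. We do not know whether it is always finite, or even countable. Lemma 3.2 uses that the boundary of a box has size $O(n)$, so the method does not settle dimension three.

## Appendix A. Estimates for the Gaussian field

Fix $\kappa=1/(4q^2)$. For a function $\xi$ on a cell $S$, set
$$[\xi]_S=\max_{S'}\ d(S')^{\kappa}\,|\text{average of }\xi\text{ over }S'|,$$
where $S'$ runs over the dyadic squares in $S$. For such a square of side $d$, with all norms taken on $S'$,
$$\Big|\int_{S'}f\xi\Big|\le Cd^{-\kappa}[\xi]_S\,\|f\|_{L^1}^{1-\kappa}\big(\|f\|_{L^1}+\|\nabla f\|_{L^1}\big)^\kappa.\tag{A.1}$$

To prove this, let $f_r$ be the average of $f$ over dyadic squares of side $r$. Write $f$ as $f_d$ plus the sum of the differences $f_r-f_{2r}$. Poincaré's inequality gives
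$$\Big|\int(f_r-f_{2r})\xi\Big|\le Cr^{-\kappa}[\xi]_S\min\big(\|f\|_{L^1},r\|\nabla f\|_{L^1}\big).$$
Summing over $r$ yields (A.1).

Let $Z^{:j:}$ and $Z_r^{:j:}$ be the Hermite polynomials of $Z$ and of its dyadic average $Z_r$, each taken with its own variance. Define
$$N_S(t)=2+\max_{1\le j\le2q}\Big([Z^{:j:}]_S+\max_{\varepsilon\le r\le1}r^{-\kappa/4}[Z^{:j:}-Z_r^{:j:}]_S\Big).$$
With $M=\sup_{3S\times[0,1]}|Z|$, define
$$\mathcal N_S=\sum_{\tilde S\subset3S}\int_0^1N_{\tilde S}(t)^{4q}\,dt+M\,1_{\{M>1/\varepsilon\}}.$$

**Lemma A.1.** *For all $p\ge1$ we have $\|\mathcal N_S\|_{L^p}\le Cp^C$, uniformly in $\varepsilon$.*

*Proof.* For $x,y\in S$ put $u=\max(|x-y|,\varepsilon)$. The lattice Green function $\mathcal G$ satisfies $|\mathcal G(x-y)|\le C\log(4/u)$ and $|\nabla\mathcal G(x-y)|\le C/u$.

Replacing one or both of $Z(x),Z(y)$ by $Z_r(x),Z_r(y)$ therefore changes their covariance by at most $C\log(4/u)\min(1,r/u)$. By Wick's formula, the covariance of $Z^{:j:}-Z_r^{:j:}$ at $x$ and $y$ is at most $Cr^\kappa u^{-3\kappa/2}$ in absolute value.

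Consequently, the average of $Z^{:j:}-Z_r^{:j:}$ over a dyadic square of side $d$, multiplied by $d^\kappa r^{-\kappa/4}$, has standard deviation at most $C(rd)^{\kappa/4}$. Likewise, $d^\kappa$ times the average of $Z^{:j:}$ has standard deviation at most $Cd^{\kappa/4}$.

Gaussian hypercontractivity bounds the $L^p$ norm of each of these variables by $p^q$ times its standard deviation. Sum the $p$-th moments over $r$, over $d$, and over the $d^{-2}$ squares of side $d$. For $p\ge16/\kappa$ this gives $\|N_S(t)\|_{L^p}\le Cp^q$. Minkowski's inequality then controls the time integral.

Finally, $Z$ has variance $O(\log(2/\varepsilon))$, and its time increments have variance at most $C\varepsilon^{-2}|t-s|$. Dudley's bound and Gaussian concentration give $\mathbb P(M>x)\le Ce^{-x}$ for $x\ge1/\varepsilon$. This controls the last term. ∎
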